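\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}\ }
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{On the failure of the Beale--Kato--Majda criterion\\ for the 2D Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct smooth solutions of the unforced 2D inviscid Boussinesq equations which blow up although their vorticity lies in $L^1_tL^\infty_x$. We also show that, in the continuation criterion of Chae and Wolf, the Type I bound on the temperature may be relaxed by the square of a double logarithm, but not by a large power of a logarithm.

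\noindent{\bf keywords:} Boussinesq equations, Beale--Kato--Majda criterion, Type I condition, blow-up
\end{abstract}

\section{Introduction}

This paper concerns the inviscid Boussinesq system on $\R^2\times(-1,0)$,
\begin{equation}\label{bou}
\begin{cases}
\partial_tv+(v\cdot\nabla)v=\theta e_2-\nabla\mathsf p,\qquad \nabla\cdot v=0,\\
\partial_t\theta+(v\cdot\nabla)\theta=0 .
\end{cases}
\end{equation}
The vorticity $\omega=\partial_1v_2-\partial_2v_1$ obeys $\partial_t\omega+v\cdot\nabla\omega=\partial_1\theta$. The system describes a buoyant fluid and is a standard model for the axisymmetric 3D Euler equations. For the Euler equations, integrability in time of $\|\omega\|_{L^\infty}$ rules out blow-up \cite{BKM}. The classical criterion for \eqref{bou} requires instead the integrability of $\|\nabla\theta\|_{L^\infty}$ \cite{CN}; see \cite{Dan,CC} for others.

The quantities $(-t)\|\nabla v\|_{L^\infty}$ and $(-t)^2\|\nabla\theta\|_{L^\infty}$ are scale invariant, and a bound on either one is called a Type I condition. Chae and Wolf \cite[Theorem 1.2]{CW}, who take the buoyancy along $e_1$, proved that a solution in $C([-1,0);W^{2,p_0})$, $2<p_0<\infty$, stays bounded in $W^{2,p_0}$ if
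\begin{equation}\label{cw1}
\int_{-1}^0(-t)\|\nabla\theta(t)\|_{L^\infty}dt<\infty,
\end{equation}
or if
\begin{equation}\label{cw2}
\int_{-1}^0\|\omega(t)\|_{\dot B^0_{\infty,\infty}}dt+\sup_{-1<t<0}(-t)^2\|\nabla\theta(t)\|_{L^\infty}<\infty .
\end{equation}
They recorded as open whether $\int_{-1}^0\|\omega\|_{L^\infty}dt<\infty$ is enough by itself. A criterion in terms of the vorticity alone had been stated by E and Shu \cite{ES}, but Danchin \cite{Dan} pointed out a gap in its proof. Our main result answers the question in the negative. We write $\ell(t)=\log(3/(-t))$.

\begin{thm}\label{thm1}
There is a solution of \eqref{bou}, with $v,\theta\in C^\infty([-1,0);H^m(\R^2))$ for all $m$ and $\theta(-1)\in C_c^\infty(\R^2)$, such that
\[
\limsup_{t\to0^-}\|\nabla\theta(t)\|_{L^\infty}=\infty,\qquad
\int_{-1}^0\big(\|\omega(t)\|_{L^\infty}+(-t)\|\partial_1\theta(t)\|_{L^\infty}\big)dt<\infty .
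\]
It can be chosen to satisfy either one of the following sets of bounds.
\begin{itemize}
\item[(i)] $(-t)\|\omega\|_{L^\infty}+(-t)^2\|\partial_1\theta\|_{L^\infty}\le C\ell^{-3/2}$, together with
\[
(-t)\|\nabla v\|_{L^\infty}\le C\log\ell,\qquad (-t)^2\|\nabla\theta\|_{L^\infty}\le C\ell^{1200}.
\]
\item[(ii)] $(-t)\|\omega\|_{L^\infty}+(-t)^2\|\partial_1\theta\|_{L^\infty}\le C(-t)^{\gamma_0}$ for some $\gamma_0>0$.
\end{itemize}
\end{thm}

\begin{rem}
(a) By (i), the Type I bound in \eqref{cw2} can be neither removed nor relaxed by the factor $\ell^{1200}$. By (ii), even a bound on $\omega$ that beats the Type I rate by a power does not prevent blow-up. Nor can $\nabla\theta$ in \eqref{cw1} be replaced by $\partial_1\theta$, the derivative that produces vorticity. The exponents are not optimized, and we do not decide whether bounded vorticity prevents blow-up.

(b) Blow-up for \eqref{bou} is known in domains with boundary \cite{EJ,CH}, for $C^{1,\alpha}$ data \cite{EP}, and with a force \cite{CLM,AB}. Very recently it was obtained from smooth data without force, by Chen, Hou and Xiang on $\mathbb T^2$ and by Shao, Wei and Zhang on $\R^2$; for these two works we rely on the account in \cite[Section 1]{SWZ}. The new feature of Theorem \ref{thm1} is the control of the vorticity. Its proof does not use these results.

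(c) Several ideas are borrowed. Cascades of layers are due to C\'ordoba, Mart\'inez-Zoroa and their coauthors \cite{CMZ,CLM}. Plane waves on an affine flow go back to \cite{CrCr}; they are used for \eqref{bou} in \cite{AB}, where the vorticity is also returned to zero before the next step. Correcting errors by a boundary value problem in time, made coercive by an upper bound on the pressure Hessian and a profile with almost nonnegative slope, comes from OpenAI's construction for the Euler equations; see \cite{Zh,ABC}, and \cite{SWZ} for a version with a free initial position. That many scales of small vorticity can add up to a large strain is central to \cite{BL,EP}. What we add is a travelling wave made of many weak layers (Steps 4--6 below), and a right inverse of the linearized equations that decays backward in time (Lemma \ref{lin}).
\end{rem}

In the opposite direction, \eqref{cw2} can be weakened beyond the Type I rate.

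\begin{thm}\label{thm2}
Let $(v,\theta)\in C([-1,0);W^{2,p_0}(\R^2))$, $2<p_0<\infty$, solve \eqref{bou}. If
\[
\int_{-1}^0\|\omega(t)\|_{\dot B^0_{\infty,\infty}}dt+\sup_{-1<t<0}\frac{(-t)^2\|\nabla\theta(t)\|_{L^\infty}}{(\log\ell(t))^2}<\infty,
\]
then $v,\theta\in L^\infty(-1,0;W^{2,p_0}(\R^2))$.
\end{thm}

\section{Proof of the Main Theorems}

We write $x^\perp=(-x_2,x_1)$ and $(x\otimes y)z=(y\cdot z)x$. The Leray projection is $\PP$, and $L^2_\sigma=\PP L^2$. In the construction $h>0$ is a small parameter, and
\begin{gather*}
Z=\log(1/h),\qquad L=h^{-200},\qquad S=h^{-5},\qquad\delta=h^{30},\qquad\Lambda=e^{1/h},\\
E(t)=\min\{1,e^{t/2}\},\qquad W(t)=\min\{1,e^{h\max(t,-S)}\}.
\end{gather*}
The constants $C$, and those implied by $\lesssim$, $\approx$ and $O$, depend neither on $h$ nor on the number of earlier steps. The symbol $o(1)$ refers to $h\to0$.

For $0<r\le1$ let $\Gamma_r(\xi)=\exp\sqrt{1+r|\xi|}$, and set
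\[
\|f\|_r=\|\Gamma_r\hat f\|_{L^2},\qquad |f|_r=\|\Gamma_r\hat f\|_{L^1}.
\]
In the second norm $\hat f$ may be a measure, so constants are allowed. We need the following properties.
\begin{itemize}
\item[(i)] $|fg|_r\lesssim|f|_r|g|_r$, \ $\|fg\|_r\lesssim|f|_r\|g\|_r$, \ and $|\nabla f|_{r/4}\lesssim\min\{r^{-1}|f|_r,\,r^{-2}\|f\|_r\}$.
\item[(ii)] $\|[\Gamma_r(D),f]g\|_{L^2}\lesssim r|\nabla f|_r\|g\|_r$.
\item[(iii)] $\|\PP(f\nabla g)\|_r+\|(1-\PP)(f\nabla^\perp g)\|_r\lesssim r^{-2}\|f\|_r\|g\|_r$.
\end{itemize}
The derivative bounds in (i) are immediate. The product bounds and (ii) hold because $\log\Gamma_r$ is subadditive and $r$-Lipschitz. In (iii) both symbols have modulus $|\xi^\perp\cdot\xi'|/|\xi+\xi'|\le\min\{|\xi|,|\xi'|\}$. For $|\xi'|\le|\xi|$ we have $\Gamma_r(\xi+\xi')\le\Gamma_r(\xi)\Gamma_r(\xi')^{1/2}$. Since $\||\xi|\Gamma_r^{-1/2}\|_{L^2}\approx r^{-2}$, (iii) follows from the inequalities of Young and Cauchy--Schwarz.

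\bigskip
\noindent{\bf Proof of Theorem \ref{thm1}:}
The solution is built in stages. Each stage starts from an unstable stratification that is almost at rest, and inserts about $Z/h$ nested layers with vorticity $O(h)$. Their vorticities alternate in sign, while their strains add up and multiply the temperature gradient by $L$. Each layer is corrected to an exact solution before the next one is inserted.

\step{Step 1: Lagrangian form and layers.}
Let $\rho\in C_c^\infty(\R^2)$. We consider maps $X(a,t)$ with $X-\mathrm{id}\in W^{2,\infty}(I;H^m)$ for all $m$, and put $F=\nabla X$. We call $X$ \emph{exact} if
\begin{equation}\label{lag}
\det F=1,\qquad \PP F^T(X''+\rho e_2)=0 .
\end{equation}
Then $X(\cdot,t)$ is a proper local diffeomorphism, hence a diffeomorphism, and $v=X'\circ X^{-1}$, $\theta=-\rho\circ X^{-1}$ solve \eqref{bou}. Whenever $F$ is invertible, the \emph{state} at a label $a$ consists of the functions of time
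\[
A=F'F^{-1},\qquad G=F^{-T}\nabla\rho,\qquad P=-(F''+e_2\otimes\nabla\rho)F^{-1}=-A'-A^2-e_2\otimes G .
\]
For exact $X$ these are $\nabla v$, $-\nabla\theta$ and $\nabla^2\mathsf p$ along a particle path. In that case $\omega=A_{21}-A_{12}$ and
\begin{equation}\label{Gom}
G'=-A^TG,\qquad\omega'=-G_1 .
\end{equation}
The second identity expresses the symmetry of $P$.

Consider an exact solution at the label $0$. For $m\ne0$ let $u=Fm$. Then $u'=Au$, and $\sigma=G\cdot u$ is constant. A \emph{layer} in the direction $u$ is a solution, for $t\ge-S$, of
\begin{equation}\label{layer}
c'=w/|u|^2,\qquad w'=\sigma u_2c,\qquad w(-S)=0 .
\end{equation}
Adding the layer means replacing $F$ by $F+cu\otimes m^\perp=(\mathrm{Id}+cu\otimes u^\perp)F$. The state changes by
\begin{equation}\label{jump}
\begin{gathered}
\Delta A=w\frac{u\otimes u^\perp}{|u|^2},\qquad\Delta\omega=-w,\qquad\Delta G=-\sigma cu^\perp,\qquad\Delta G_1=w',\\
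\Delta P=-\Big(\Delta G_2+2w\frac{u^\perp\cdot Au}{|u|^2}\Big)\frac{u^\perp\otimes u^\perp}{|u|^2}.
\end{gathered}
\end{equation}
The first line is a direct computation. It shows that \eqref{Gom} is preserved, so $\Delta P$ is symmetric. Since $u$ is unchanged and $u''+Pu=-\sigma e_2$, we have $\Delta Pu=0$. Taking the trace of $P$ now gives the second line. All these increments are linear in $(c,w)$.

\step{Step 2: Correction of an approximate solution.}
Let $I=[T_0,T_1]$ with $-\Lambda\le T_0\le-2S$ and $1\le T_1\lesssim Z$. We say that $X$, exact or not, satisfies $(H_r)$ if $\det F\ge\frac12$ and
\begin{gather}
|\partial_t^iF|_r+|\nabla\rho|_r\le\Lambda\qquad(i\le2),\label{H0}\\
|A|+|G_1|\le2\delta,\quad-2\delta\le G_2\le4\qquad\text{on }\R^2\times[-2S,1],\label{H1}\\
Px\cdot x\le\pi(t)|x|^2\ \text{ on }\R^2\times I,\quad\text{where }\pi\ge0,\ \int_I(T_1-t)\pi\,dt\le\tfrac12 .\label{H2}
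\end{gather}
Put $[f]=\operatorname{ess\,sup}_I\|f(t)\|_{L^2}/W(t)$ and $[\eta]_2=[\eta]+[\eta']+[\eta'']$. Define
\[
\D\eta=(F\eta)''+PF\eta=F\eta''+2F'\eta'-(\eta\cdot\nabla\rho)e_2 .
\]

\begin{lem}\label{lin}
Under $(H_r)$ there is a linear map $f\mapsto\eta$ with $\eta(t)\in L^2_\sigma$, $\PP F^T(\D\eta-f)=0$ and $[\eta]_2\le\Lambda^C[f]$.
\end{lem}

\begin{proof}
We treat separately the parts $f_0,f_1,f_2$ of $f$ supported in $t<-S$, $-S\le t\le0$ and $t>0$. Errors are measured modulo fields annihilated by $\PP F^T$.

(a) If $\zeta(T_1)=0$, then $\|\zeta(t)\|_{L^2}^2\le(T_1-t)\int_t^{T_1}\|\zeta'\|_{L^2}^2$. Hence, by \eqref{H2}, for every $t_0\in I$ the form
\[
Q_{t_0}(\zeta,\phi)=\int_{t_0}^{T_1}\big(\langle\zeta',\phi'\rangle-\langle P\zeta,\phi\rangle\big)dt
\]
satisfies $Q_{t_0}(\zeta,\zeta)\ge\frac12\int_{t_0}^{T_1}\|\zeta'\|_{L^2}^2$ on the space
\[
\mathcal V_{t_0}=\{F\eta:\ \eta\in H^1(t_0,T_1;L^2_\sigma),\ \eta(T_1)=0\}.
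\]
The Lax--Milgram lemma gives $\zeta=F\eta\in\mathcal V_{T_0}$ with $Q_{T_0}(\zeta,\phi)=-\int\langle f_0,\phi\rangle$ for all $\phi\in\mathcal V_{T_0}$. This equation gives
\[
(\PP F^T\zeta')'=\PP\big(F'^T\zeta'-F^TP\zeta+F^Tf_0\big).
\]
The operator $\PP F^TF$ on $L^2_\sigma$ is Lipschitz in $t$, and its inverse has norm at most $\Lambda^C$. So we can bound first $\eta''$ in $L^2_tL^2$, and then $\eta',\eta''$ in $L^\infty_tL^2$, by $\Lambda^C\sup\|f_0\|_{L^2}$. Since $W$ takes its minimum on the support of $f_0$, we get $[\eta]_2\le\Lambda^C[f_0]$. Errors supported in $t<-S$ can thus be removed exactly, and we ignore them below.

(b) Let $F_0,G^0$ be the values of $F,G$ at $t=0$, and let $\Pi$ be the orthogonal projection onto $\mathcal H=F_0L^2_\sigma$. Define a self-adjoint operator $b$ on $\mathcal H$, with $0\le b\le2$, by
\[
b^2U=\Pi\big((G^0_2)_+U_2e_2\big).
\]
Write $U=F_0\eta$, so that $\eta\cdot\nabla\rho=G^0\cdot U$. By \eqref{H1},
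\begin{equation}\label{slow}
\|G^0\cdot U\|_{L^2}\lesssim\|bU\|_{L^2}+\delta\|U\|_{L^2}.
\end{equation}
On $[-2S,1]$ we have $FF_0^{-1}=\mathrm{Id}+O(S\delta)$. If $\Pi k=0$, then $\PP F^T$ annihilates $F^{-T}F_0^Tk=k+O(S\delta)k$. Therefore, on this interval, a solution of $U''-b^2U=\Pi f$ solves our equation with an error
\[
O(S\delta)\big(\|U\|_{L^2}+\|U'\|_{L^2}+\|U''\|_{L^2}+\|f\|_{L^2}\big).
\]

We solve $(\partial_t-b)(\partial_t+b)U=\Pi f_1$ on $[-S,0]$ as follows. The factor $\partial_t+b$ is integrated forward. The factor $\partial_t-b$ is integrated forward on the spectral subspace $\{b\le h\}$, and backward on $\{b>h\}$. Each integration costs at most $CS$ in the norm $[\,\cdot\,]$. Extend $U$ past both endpoints by its first order Taylor polynomials, cut off within unit distance. Then $[U]_2\lesssim S^2[f_1]$, and the errors $\tilde f_1$ in $[-S,0]$ and $\tilde f_2$ in $t>0$ satisfy
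\begin{equation}\label{err1}
[\tilde f_1]\lesssim S^3\delta[f_1],\qquad[\tilde f_2]\lesssim S^2[f_1].
\end{equation}

(c) Find $\zeta=F\eta\in\mathcal V_0$ with
\[
Q_0(\zeta,\phi)+\langle b\zeta(0),\phi(0)\rangle=-\int_0^{T_1}\langle f_2,\phi\rangle\,dt\qquad\text{for all }\phi\in\mathcal V_0 .
\]
As in (a), $\eta$ solves the equation for $t>0$ with the bound $\Lambda^C[f_2]$. Moreover $\Pi\zeta'(0)=b\zeta(0)$, and $\beta:=\|\zeta(0)\|_{L^2}\lesssim Z^2[f_2]$. Hence $U'(0^+)=\Pi(\zeta'-A\zeta)(0)=b\zeta(0)+O(\delta\beta)$.

Split $\zeta(0)=U^s+U^f$ according to $\{b\le h\}$ and $\{b>h\}$. Replace $U$ by $U-U^s$ for $t>0$, and set $U=e^{tb}U^f$ on $[-S,0]$, extended to the left as in (b). The subtraction creates the error $\D(F_0^{-1}U^s)=-(G^0\cdot U^s)e_2$, which is $O(h\beta)$ for all $t>0$ by \eqref{slow}. The new $U$ is continuous at $0$, and $U'$ jumps there by $\iota=bU^s+O(\delta\beta)=O(h\beta)$. We remove the jump by subtracting $t\iota$, times a cutoff, on $[0,1]$. Since $\|e^{tb}U^f\|_{L^2}\le\beta W(t)$ on $[-S,0]$, the errors satisfy
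\begin{equation}\label{err2}
[\tilde f_1]\lesssim S\delta Z^2[f_2],\qquad[\tilde f_2]\lesssim hZ^2[f_2].
\end{equation}

As $S^4\delta=h^{10}$, \eqref{err1} and \eqref{err2} show that the error map has norm $o(1)$ with respect to $S^3[f_1]+[f_2]$. A Neumann series completes the proof.
\end{proof}

\begin{lem}\label{cor}
There is an absolute constant $C_1$ with the following property. Let $X$ satisfy $(H_r)$ and
\begin{equation}\label{res}
\begin{gathered}
\det F=1+\dv f,\qquad F^T(X''+\rho e_2)=\text{a gradient}+g,\\
\|\partial_t^if\|_r+\|g\|_r\le\Lambda^{-C_1}r^2W\qquad(i\le2).
\end{gathered}
\end{equation}
Then there is an exact solution $X+\zeta$ such that, with $r'=\Lambda^{-C_1}r$,
\[
\|\partial_t^i\zeta\|_{r'}+|\partial_t^i\nabla\zeta|_{r'}\le\Lambda^{-10}W\qquad(i\le2).
\]
\end{lem}

\begin{proof}
Put $\zeta=F\eta$, where $\eta$ need not be divergence free. By the Piola identity,
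\[
\det(F+\nabla\zeta)=\det F+\dv\big((\det F)\eta-\zeta_1\nabla^\perp\zeta_2\big).
\]
With $Y=X''+\rho e_2$ we have $(\nabla\zeta)^TY=\nabla(\zeta\cdot Y)-(\nabla Y)^T\zeta$ and $F^T\nabla Y-(\nabla Y)^TF=\nabla g-(\nabla g)^T$. So it suffices to solve
\begin{align*}
(1-\PP)\eta&=-(1-\PP)\big(f+(\dv f)\eta-\zeta_1\nabla^\perp\zeta_2\big),\\
\PP F^T\D\eta&=-\PP\big(g+(\nabla g-(\nabla g)^T)\eta+(\nabla\zeta)^T\zeta''\big).
\end{align*}
Measure $\eta$ and the first line by $[\,\cdot\,]_2$, and the second line by $[\,\cdot\,]$. By Lemma \ref{lin}, the operator on the left has a right inverse of norm at most $\Lambda^C$.

Let $\bar r=\Lambda^{-C_2}r$. By (i) and (ii), conjugation with $\Gamma_{\bar r}(D)$ changes this operator by at most $\Lambda^{C-C_2}$. We fix $C_2$ so large that there is still a right inverse of norm $\Lambda^C$ when $L^2$ is replaced by $\|\cdot\|_{\bar r}$. In these norms the terms on the right are bounded as follows. The source is at most $\Lambda^{2C_2-C_1+1}\bar r^2$. The linear terms have norm $O(\Lambda^{-C_1})$, by (i). The bilinear terms have norm at most $\Lambda^C\bar r^{-2}$, by (iii). For large $C_1$, the contraction principle gives a solution of norm at most $\Lambda^{-12}\bar r^2$. Now use (i).
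\end{proof}

\step{Step 3: Inserting a layer.}
Fix an even function $\chi$ of Gevrey class $3/2$, supported in $[-1,1]$, with $0\le\chi\le1$ and $\chi=1$ near $0$. Let $\varphi$ be the odd function with
\[
\varphi'(x)=\chi(x)-\Lambda^{-10}\chi(\Lambda^{-10}x).
\]
It is supported in $|x|\le\Lambda^{10}$, and so is a primitive $\Phi$ of it.

\begin{lem}\label{thin}
Let $X$ be exact and satisfy \eqref{H0}. Take a layer, normalized by $|m|=1$, and suppose that $y=cu$ satisfies $|\partial_t^iy|\le ME(t)$ for $i\le2$, where $M\le\Lambda$. Then there is a map $\tilde X$ which satisfies \eqref{res} with a radius $d=\Lambda^{-C}r$ in place of $r$, and has these properties:
\begin{itemize}
\item[(a)] $\tilde X=X$ for $t\le-S$, and $|\partial_t^i(\tilde F-F)|_d\lesssim M$ for $i\le2$.
\item[(b)] At each label, either $\tilde F=F$, or
\[
\tilde F(a,\cdot)=F(0,\cdot)+\kappa(a)\,y\otimes m^\perp+O(\Lambda^{-9})
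\]
together with two time derivatives. Here $\kappa(a)\in[0,1]$, and $y$ is read as $0$ for $t<-S$. At $a=0$ the second case holds with $\kappa=1$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varepsilon=\Lambda^{-C_3}$ with $C_3$ large, and let $d=\varepsilon^2r$. Evaluating $\varphi,\Phi$ at $m^\perp\cdot a/d$ and $\chi,\chi'$ at $m\cdot a/(\varepsilon r)$, set
\[
\psi=d\varphi\chi,\qquad\Psi=d^2\Phi\chi,\qquad\psi_1=\varepsilon d\,\Phi\chi' .
\]
Then
\begin{equation}\label{Psi}
\nabla\Psi=\psi m^\perp+\psi_1m,\qquad\nabla^\perp\Psi=-\psi m+\psi_1m^\perp .
\end{equation}
By scaling, $|\nabla\psi|_d\lesssim1$ and
\[
\varepsilon\|\psi\|_d+\|\psi_1\|_d+r^{-1}\|a\psi\|_d\le\Lambda^C\varepsilon d\,(d\varepsilon r)^{1/2}=\Lambda^C\varepsilon^{1/2}d^2,
\]
with $C$ independent of $C_3$. If $|k|_r\lesssim\Lambda$, we write $k(a)-k(0)=a\cdot\int_0^1\nabla k(xa)\,dx$ and obtain from (i)
\begin{equation}\label{freeze}
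\|(k-k(0))\psi\|_d\le\Lambda^C\varepsilon^{1/2}d^2 .
\end{equation}

First let $\tilde X=X+y\psi$ for $t\ge-S$. Since $(y\cdot y'')\psi\nabla\psi$ is a gradient,
\[
\det\tilde F=1+\dv(\psi F^{-1}y),\qquad \tilde F^T(\tilde X''+\rho e_2)=\text{a gradient}+\psi F^T(y''+Py).
\]
The entries of $F^{-1}$ and of $F^TP=-(F''+e_2\otimes\nabla\rho)^T$ are bounded by \eqref{H0}. So \eqref{freeze} allows us to freeze all coefficients at $a=0$. There $F^{-1}y=cm$. Also $F^T(y''+Py)$ is parallel to $m^\perp$ there, because $u\cdot(y''+Py)=w'-\sigma u_2c=0$. By \eqref{Psi}, we may therefore take $f$, with two time derivatives, and $g$ of size $\Lambda^C\varepsilon^{1/2}d^2E(t)$. Note that $E\le W$.

Finally, multiply $y$ by $1-\chi(t+S)$ and extend it by zero. This adds errors of size $\Lambda^Ce^{-S/2}\|\psi\|_d\le\varepsilon d^2e^{-hS}$. For large $C_3$ we obtain \eqref{res} and (a). On the support of $\psi$ we have $|a|\lesssim\varepsilon r$ and $\nabla\psi=\varphi'\chi\,m^\perp+O(\Lambda^C\varepsilon)$. Thus (b) holds with $\kappa=(\varphi'\chi)_++O(\Lambda^{-10})$.
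\end{proof}

\step{Step 4: A travelling wave of layers.}
Let $K(z)$ be the increasing solution of
\[
K''=\frac{1-e^{-K}}{\cosh2K},\qquad K=e^z+O(e^{2z})\quad(z\to-\infty).
\]
It is found from $K'^2=2\int_0^K(1-e^{-x})/\cosh(2x)\,dx$. Put
\[
p=e^K,\qquad q=e^{-K},\qquad s=q/p,\qquad\lambda=K',\qquad\mu=2(1-q).
\]
Then $\lambda$ increases to a finite limit, $|\lambda'|+|\lambda''|\lesssim\lambda$, and
\begin{equation}\label{wave}
\lambda'=\frac{\mu}{p^2+q^2},\qquad\mu'=2q\lambda,\qquad\lambda\approx\mu\approx\min\{1,e^z\}.
\end{equation}
Define $t_*\approx Z$ by $p(t_*-300Z)=L$. From now on
\[
T_1=t_*+1,\qquad N=\lceil T_1/h\rceil,\qquad z_j(t)=t-300Z-(N-j)h .
\]
For $0\le t\le T_1$ and $0\le j\le N+440$ consider the chain
\begin{equation}\label{chain}
\begin{aligned}
p_{j+1}&=p_{j-1}+c_jp_j+\epsilon_j^1,&\qquad c_j'&=w_j/(p_j^2+q_j^2),\\
q_{j+1}&=q_{j-1}-c_jq_j+\epsilon_j^2,& w_j'&=2q_jc_j,
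\end{aligned}
\end{equation}
with $c_j(0)=2h\alpha_je^{z_j(0)}$ and $w_j(0)=\nu_jc_j(0)$. Its \emph{data} are the $C^1$ functions $p_{-1},q_{-1},p_0,q_0,h^{-500}\epsilon_j$ and the numbers $\alpha_j,\nu_j$. They may be complex, and we measure them by the maximum of their norms. The \emph{model data} are $p_{-1}=q_{-1}=p_0=q_0=\alpha_j=1$, $\nu_j=2$, $\epsilon_j=0$. We put $s_j=q_j/p_j$. In a formula with index $j$, the functions $p,q,s,\lambda,\mu$ are evaluated at $z_j(t)$.

\begin{lem}\label{stab}
If the data are within $O(\vartheta)$ of the model data, where $h\le\vartheta\le h^{1/2}$, then \eqref{chain} has a solution, which is holomorphic in the data, and
\begin{gather}
\Big|\frac{c_j}{2h\lambda}-1\Big|+\Big|\frac{p_j}p-1\Big|+|s_j-s|+\frac{|w_j-2h\mu|}{h\lambda p}\lesssim Z^2\vartheta,\label{close}\\
|s_j+s_{j+1}|+|s_j'+s_{j+1}'|\lesssim Zp^{-2},\qquad|s_j|+|s_j'|\lesssim h^{-2}.\label{pair}
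\end{gather}
\end{lem}

\begin{proof}
Let $\hat c_j=c_j/(2h\lambda)$. Let $\gamma(z)$ be the supremum of $|\hat c_i(t)-1|$ over the pairs $(i,t)$ constructed so far with $z_i(t)\le z$, or $0$ if there are none. By induction on $j$ and continuity in $t$ we may assume $\gamma\le h^{1/4}$, provided we improve this bound. Set $R(z)=\vartheta+\int_{-\infty}^z\lambda\gamma$.

We have $p(z+h)=p(z-h)+2h\lambda p(z)+O(h^3p)$, and both main terms are positive. So $x_j=|p_j/p-1|$ satisfies
\[
x_{j+1}\le(1+Ch^3)\max\{x_j,x_{j-1}\}+Ch\lambda\gamma(z_j)+Ch^3 .
\]
As $\lambda\gamma$ is nondecreasing, this gives $x_j\lesssim R(z_j)$. Next, $D_j=p_jq_{j+1}+p_{j+1}q_j$ is independent of $j$, except for the terms containing the $\epsilon_j$. Thus $D_j=2+O(\vartheta)$. Moreover
\[
s_{j+1}-s_{j-1}=-\frac{c_jD_{j-1}}{p_{j+1}p_{j-1}}+O(h^3),\qquad s(z+h)-s(z-h)=-\frac{4h\lambda}{p^2}+O(h^3).
\]
Since $\int_\R\lambda p^{-2}<\infty$, we obtain $|s_j-s|\lesssim R(z_j)$.

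Let $n_j=p_j^2+q_j^2$, $n=p^2+q^2$ and $V=(\lambda w_j-\mu c_j)/(2h)$. By \eqref{wave} and \eqref{chain},
\begin{align*}
V'&=\mu\Big(\frac V\lambda+\mu\hat c_j\Big)\Big(\frac1n-\frac1{n_j}\Big)+2\lambda^2\hat c_j(q_j-q),\\
\hat c_j'&=\frac V{\lambda^2n_j}+\frac\mu\lambda\hat c_j\Big(\frac1{n_j}-\frac1n\Big).
\end{align*}
Here $n_j=n(1+O(R))$ and $q_j-q=O(pR)$. At $t=0$ we have $V=O(\vartheta\lambda^2)$ and $\hat c_j=1+O(\vartheta)$. Since $\int_{-\infty}^z\lambda^2p\le\lambda(p-1)\lesssim\lambda^2p$, we get $|V|\lesssim\lambda^2pR$, and then $|\hat c_j'|\lesssim R/p$. Integrating and using Fubini's theorem,
\[
\gamma(z)\lesssim Z\vartheta+\int_{-\infty}^z\gamma(x)\Big(\lambda(x)\int_x^\infty\frac{dx'}{p(x')}\Big)dx .
\]
The expression in parentheses is integrable on $\R$. Gronwall's lemma gives $\gamma\lesssim Z\vartheta$ and $R\lesssim Z^2\vartheta$. This closes the induction and proves \eqref{close}. Each step solves a linear ODE with $n_j\neq0$, so the solution is holomorphic in the data.

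Now $c_j'=O(h\lambda)$. Differentiating the recursion expresses $p_{j+1}'/p_{j+1}$ as $O(h)$ plus a combination of $p_j'/p_j$ and $p_{j-1}'/p_{j-1}$, whose coefficients have moduli adding up to $1+O(hZ^2\vartheta)$. Hence $|p_j'/p_j|\lesssim Z$. In the same way the second recursion gives $|q_j'|\lesssim Zp$, so that $D_j'=O(1)$. The identity $s_j+s_{j+1}=D_j/(p_jp_{j+1})$ yields the first part of \eqref{pair}. Summation in $j$ yields the second.
\end{proof}

\step{Step 5: The main layers of a stage.}
We call an exact solution on $I=[T_0,T_1]$, $-\Lambda\le T_0\le-2S$, \emph{prepared at level $h$} if the following conditions hold.
\begin{itemize}
\item[(P1)] $|A|+|G_1|\le\delta$ and $-\delta\le G_2\le3$ on $\R^2\times[-2S,T_1]$.
\item[(P2)] At the label $0$, $|A_{12}|+|A_{21}|+|G_1|\le h^{230}$ and $|P|\le h^{-1}$ on $[-2S,T_1]$. Also $|G_2(0,0)-2|\le h^{230}$.
\item[(P3)] \eqref{H2} holds with $\frac14$ in place of $\frac12$.
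\item[(P4)] \eqref{H0} holds with $\Lambda^{1/2}$ in place of $\Lambda$, for some $r\ge\exp(-h^{-3})$.
\end{itemize}
To such a solution we add $N+3$ layers, applying Lemma \ref{thin} and then Lemma \ref{cor} to each. Each time, $F(0,\cdot)$ changes as in Step 1, up to $O(\Lambda^{-9})$ with two time derivatives. The resulting errors in the states, and in the vectors $u^j$ below, add up to $O(\Lambda^{-5})$. We call them \emph{negligible} and omit them from the estimates. The estimates for a layer involve only the errors made before it. This will allow us, in Step 7, to verify the hypotheses of the two lemmas by induction.

In this step and the next we work at the label $0$. Choose vectors $m_\pm$ such that $u^0=Fm_+$ and $u^{-1}=Fm_-$ satisfy
\[
u^0+u^{-1}=(G_2,-G_1),\qquad u^0-u^{-1}=(0,4/G_2)\qquad\text{at }t=0 .
\]
Then $\det(u^{-1},u^0)=2$ and $G\cdot u^0=-G\cdot u^{-1}=2$. For $j=0,\dots,N$, the $j$-th layer has the direction
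\[
u^j=Fm_\pm=(p_j,(-1)^jq_j),\qquad\pm=(-1)^j,
\]
where $F$ belongs to the current solution. We write its amplitude as $(c,w)=-\frac12(-1)^j(c_j,w_j)$, and normalize it by $c_j(0)=2he^{z_j(0)}$. Then $\sigma=2(-1)^j$, and $u^{j+1}=u^{j-1}+c_ju^j$ up to a negligible error. So \eqref{chain} holds on $[-S,T_1]$ with negligible $\epsilon_j$. After the $j$-th layer, $G=(u^j+u^{j+1})^\perp$.

Let $\bar p=\exp\int_0^tA_{11}=1+O(S\delta)$, computed from the prepared solution. We claim that on $[-S,0]$
\begin{equation}\label{early}
(p_j,q_j)=(\bar p,1/\bar p)+O(h^{225}),\qquad|c_j|+|w_j|\lesssim h^{301}e^{t/2}.
\end{equation}
For $j=-1,0$ the first bound follows from (P2), and it holds in $C^1[-S,T_1]$. Given the first bound for $j$, the ratio $\nu=w_j/c_j$ solves
\[
\nu'=2q_j-\nu^2/(p_j^2+q_j^2),\qquad\nu(-S)=0 .
\]
Hence $0\le\nu\le3$, and $c_j'/c_j\ge\frac12$ for $t\ge-S+C$. As $c_j(0)\le2h^{301}$, the second bound follows. Summing the increments $c_ju^j$ continues the induction. The same Riccati equation gives $\nu_j=\bar\nu+O(h^{220})$, where $\bar\nu=2+O(S\delta)$ is the value at $t=0$ obtained with the coefficients $(\bar p,1/\bar p)$.

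For the estimates, we continue the chain beyond the layers already built by taking $\alpha_j=1$, $\nu_j=\bar\nu$, $\epsilon_j=0$. Lemma \ref{stab} applies with $\vartheta=h$. We need a much better bound on the slopes, namely
\begin{equation}\label{tilt}
|s_j|+|s_j'|\lesssim Zp^{-2}+h^{217}\qquad(0\le j\le N+1,\ 0\le t\le T_1).
\end{equation}
To prove it, consider for complex $|x|<h^{1/2}$ the data $\mathbf d(x)$ given by
\[
p_{-1}=p_0=\bar p,\qquad q_{-1}=q_0=1/\bar p,\qquad\alpha_j=e^x,\qquad\nu_j=\bar\nu,\qquad\epsilon_j=0 .
\]
For $0\le i\le440$, the shifted sequence $j\mapsto(p_{j+i},q_{j+i},c_{j+i},w_{j+i})$ again solves \eqref{chain}. Its data are within $O(h^{220})$ of $\mathbf d(ih)$, because $z_0\le-300Z$ implies that $c_0,\dots,c_{440}$ are $O(h^{301})$ in $C^1$. By \eqref{pair} and Cauchy's estimate, $s_j(t)$ and $s_j'(t)$ are Lipschitz in the data with constant $Ch^{-5/2}$. Thus
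\[
s_{j+i}(t)=s_j(t;\mathbf d(ih))+O(h^{217}).
\]
By Cauchy's estimate in $x$, the $440$-th difference in $i$ of the first term on the right is $O(h^{-2}h^{220})$. On the other hand, \eqref{pair} gives $s_{j+i}=(-1)^is_j+O(Zp^{-2})$. So the same difference of the left side equals $2^{440}s_j+O(Zp^{-2})$. The argument applies equally to $s_j'$. This proves \eqref{tilt} for $j\le N$, and \eqref{pair} gives it for $j=N+1$.

We deduce that on $[0,T_1]$ the state after the $j$-th layer satisfies
\begin{equation}\label{state}
A=\operatorname{diag}(\lambda,-\lambda)+O(h^{1/3}),\qquad G_1=O(h^{1/3}),\qquad G_2=2p\,(1+O(h^{1/3})).
\end{equation}
Indeed $G_2=p_j+p_{j+1}$, while \eqref{close} and \eqref{tilt} give
\begin{equation}\label{G1}
|G_1|=|q_j-q_{j+1}|\lesssim\min\{Z^2hp,\ Z/p+h^{17}\}\lesssim Z^2h^{1/2}.
\end{equation}
By \eqref{Gom}, (P2) and \eqref{early}, it follows that $|\omega|\lesssim Z^3h^{1/2}$. Next, \eqref{jump}, \eqref{close} and \eqref{tilt} give
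\begin{align*}
\Delta A_{11}&=\frac{w_js_j}{2(1+s_j^2)}=h\lambda'+O(Z^3h^2),\\
(-1)^j\Delta A_{21}&=\frac{w_js_j^2}{2(1+s_j^2)}=h\frac{\mu s^2}{1+s^2}+O(Z^3h^2).
\end{align*}
The functions $\lambda'$ and $\mu s^2/(1+s^2)$ have bounded variation. Summing over the layers, we find $A_{11}=\lambda+O(Z^4h)$ and $A_{21}=O(Z^4h)$. This proves \eqref{state}.

On $[0,T_1]$ these layers decrease the pressure Hessian. In fact, the expression in parentheses in \eqref{jump} equals
\begin{equation}\label{sign}
c_jp_j+4A_{11}\Delta A_{11}+O(h^{1/3}|w_j|)=2h\lambda p+4h\lambda\lambda'+o(h\lambda p)>0 .
\end{equation}

Finally, the slope $\varsigma=(-1)^Ns_N$ of $u^N$ solves $\varsigma'=A_{21}-2A_{11}\varsigma-A_{12}\varsigma^2$. So after the $N$-th layer, \eqref{tilt} and \eqref{G1} give
\begin{equation}\label{near}
|A_{21}|\lesssim h^{217},\qquad|G_1|\lesssim h^{17}\qquad\text{for }|t-t_*|\le1 .
\end{equation}

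\step{Step 6: Two levelling layers.}
To recover (P2) we must make $G_1$ and $\omega$ much smaller at $t_*$. In this step $p=p(t-300Z)$, and the background satisfies \eqref{state} with $j=N$. For $|\sigma|\in\{1,L^{1/2}\}$, let $u$ solve $u'=Au$ with $u_1(t_*)=1$ and $G\cdot u=\sigma$. On $[0,T_1]$,
\[
u_2=\frac{\sigma-G_1u_1}{G_2},\qquad u_1'=(\lambda+O(h^{1/3}))u_1+O(h^{1/3}|\sigma|/p).
\]
Integrating from $t_*$, we get
\begin{equation}\label{u}
u_1=(1+o(1))\frac pL+o\Big(\frac{|\sigma|}p\Big),\qquad u_2=(1+o(1))\frac\sigma{2p}.
\end{equation}
This remains true on $[-S,0]$, where $A=O(\delta)$.

Take a layer in this direction, and put $w_*=|w(t_*)|$. Since $\sigma u_2>0$, the functions $c,w,w'$ have one common sign, $|c|$ and $|w|$ increase, and $|w'|\approx\sigma^2|c|/p$. Hence $|w'(t)|\lesssim|w(t+1)|$. For $|t-t_*|\le1$ we have $|u|\approx1$, and the system for $(w,\sigma^2c/L)$ has bounded coefficients. For $t\le150Z$ we have $\sigma u_2=(\frac12+o(1))\sigma^2$ and $|u|^2=(\frac14+o(1))\sigma^2$, so the layer decays backward as in \eqref{early}. Altogether,
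\begin{equation}\label{wb}
|w|+|w'|\lesssim w_*\min\{1,h^{75}e^{t/2}\}\qquad\text{on }[-S,T_1].
\end{equation}
Whichever sign we need for $c$, we give $\sigma$ the opposite sign. Then $\Delta G_2=|\sigma c|u_1$, and \eqref{u} and \eqref{jump} give
\begin{equation}\label{lev}
-|w'|\le\Delta G_2\lesssim p|w'|,\qquad\Delta P\le C(|w|+|w'|)\,\mathrm{Id}.
\end{equation}

Suppose $|\sigma|=L^{1/2}$. Then $|w'(t_*)|\approx|c(t_*)|\gtrsim|w(t_*-1)|$, and $w_*\le|w(t_*-1)|+C|c(t_*)|$. Hence $w_*\lesssim|w'(t_*)|$. We add such a layer with $w'(t_*)=-G_1(t_*)$. By \eqref{near}, $w_*\lesssim h^{17}$, and near $t_*$ we have $|\Delta A_{21}|\lesssim w_*/L$. So \eqref{state} and \eqref{near} persist, and now $G_1(t_*)=0$.

Suppose $|\sigma|=1$. Let $\hat t$ be the time at which $p=L^{2/3}$. On $[\hat t,t_*]$ we have $|u|\gtrsim p/L$, and therefore
\[
|c(t_*)|\lesssim L^{2/3}|w'(\hat t)|+w_*\int_{\hat t}^{t_*}\frac{L^2}{p^2}\,dt\lesssim L^{2/3}w_* .
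\]
Hence $|w'(t_*)|\lesssim L^{-1/3}w_*$. We add such a layer with $w(t_*)=\omega(t_*)=O(h^{1/3})$. Near $t_*$ it changes $A_{21}$ by $O(L^{-2})$. Thus \eqref{state} persists, and up to negligible errors
\begin{equation}\label{final}
\omega(t_*)=0,\qquad|G_1(t_*)|\lesssim h^{66},\qquad|A_{21}|\lesssim h^{217}\ \text{ for }|t-t_*|\le1 .
\end{equation}

\step{Step 7: Completion of a stage.}
Compare any state at the label $0$ met in Steps 5 and 6 with that of the prepared solution. By \eqref{early}, \eqref{close}, \eqref{state}, \eqref{sign}, \eqref{wb} and \eqref{lev}, the total increments satisfy
\begin{equation}\label{total}
\begin{gathered}
|\Delta\omega|+|\Delta G_1|\lesssim h^{1/3}E,\qquad|\Delta A|\lesssim E,\qquad|\Delta G|+|\Delta P|\lesssim LE,\\
\Delta P\le Ch^{1/3}E\,\mathrm{Id},\qquad|\Delta A|+|\Delta G|\lesssim h^{75}\ \text{ for }t\le1 .
\end{gathered}
\end{equation}
Lemma \ref{thin}(b) and the linearity of \eqref{jump} give the following property of every map, exact or approximate, that occurs in the stage.
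\begin{itemize}
\item[$(*)$] At each label the state is, up to a negligible error, either that of the prepared solution, or a convex combination of two consecutive states at the label $0$.
\end{itemize}
Hence \eqref{H1} holds throughout the stage. So does \eqref{H2}, since the integral there grows by at most $CZ^2h^{1/3}$.

Let $M_0\le\Lambda^{1/2}$ bound the left side of \eqref{H0} at the start of the stage. At the label $0$ we have $\int_{-S}^{T_1}|A|\lesssim Z$ and $|G|+|P|\lesssim L$ on $[-S,T_1]$. So $F,F',F''$ are at most $h^{-C}M_0$ there, before and after each layer. For $t\le0$ every layer satisfies $|c||u|^2+|w|+|w'|\lesssim e^{t/2}$. Thus Lemma \ref{thin} applies with $M=h^{-C}M_0$. The increments of $|\partial_t^iF|_r$ add up to at most $h^{-C}M_0$, so \eqref{H0} holds as well. This justifies, by induction, every use of Lemmas \ref{cor} and \ref{thin}. We record the cost of the stage:
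\begin{equation}\label{cost}
\begin{gathered}
M_0\text{ is multiplied by at most }h^{-C},\qquad\log(1/r)\text{ grows by at most }CZh^{-2},\\
\text{and the integral in \eqref{H2} grows by at most }CZ^2h^{1/3}.
\end{gathered}
\end{equation}

Let $\tau=(2/G_2(0,t_*))^{1/2}=(1+o(1))h^{100}$, computed from the final solution. Replace $X(t)$ and $\rho$ by $X(t_*+\tau t)$ and $\tau^2\rho$. This preserves \eqref{lag}, multiplies $A$ by $\tau$, and multiplies $G$ and $P$ by $\tau^2$. It does not increase the quantities in \eqref{cost}.

Let $h^{1.01}\le\tilde h\le h$. In the old time variable, the interval $[-2S,T_1]$ of level $\tilde h$ lies in $|t-t_*|\le h^{94}$. On this set, $(*)$ and \eqref{state} give
\[
|A|+|G_1|\lesssim1,\qquad-1\le G_2\le(2+o(1))L
\]
at all labels. At the label $0$, \eqref{Gom} and \eqref{final} give $|G_1|\lesssim h^{66}$, and then $|\omega|+|A_{12}|+|A_{21}|\lesssim h^{160}$. After rescaling, these last two bounds become $h^{266}$ and $h^{260}$, and $|P|\lesssim1$. So the rescaled solution satisfies (P1) and (P2) at level $\tilde h$.

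\step{Step 8: Iteration and passage to the limit.}
Fix a large $k_0$ and a sequence $(h_k)_{k\ge0}$ with
\[
h_k^{1.01}\le h_{k+1}\le h_k\le(k+k_0)^{-6}.
\]
From now on a subscript $k$ refers to the level $h_k$. At level $h_0$ take $T_0=-2S_0$, $X=\mathrm{id}$ and $\rho=2\varphi(a_2)\chi(\varepsilon a_1)$. Then
\[
\rho e_2=\nabla\big(2\Phi(a_2)\chi(\varepsilon a_1)\big)-2\varepsilon\Phi(a_2)\chi'(\varepsilon a_1)e_1,
\]
and the last term is at most $\Lambda_0^C\varepsilon^{1/2}$ in the norm $\|\cdot\|_1$. Also $A=0$, $G=\nabla\rho$ and $P=-e_2\otimes\nabla\rho$, where $-2\Lambda_0^{-10}\le\partial_2\rho\le2$ and $|\partial_1\rho|\le\Lambda_0^C\varepsilon$. For small $\varepsilon$, Lemma \ref{cor} applies with $r=1$. It gives a solution prepared at level $h_0$, with $M_0\lesssim1$.

We now repeat Steps 5--7. Since $k+1\le h_k^{-1/6}$, \eqref{cost} shows that at level $h_k$
\[
M_0+|T_0|\le h_k^{-C(k+1)}\le\Lambda_k^{1/2},\qquad\log(1/r)\le C(k+1)Z_kh_k^{-2}\le h_k^{-3}.
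\]
The sum $\sum Z_k^2h_k^{1/3}$ is small for large $k_0$. So (P3) and (P4) hold at every level, and the iteration never stops.

Return to the time variable of level $h_0$. Let $t_k$ and $\tau_k$ be the time origin and the time unit of level $h_k$, and let $X_k$ be the prepared solution at that level. Then
\[
\tau_{k+1}\approx h_k^{100}\tau_k,\qquad t_{k+1}-t_k\approx Z_k\tau_k,\qquad\tau_k^{-2}\le\Lambda_k .
\]
Thus $t_k$ increases to a finite limit $T$, and $d_k:=T-t_k\approx Z_k\tau_k$. Every $X_k$ is defined on $[-2S_0,T]$.

Fix $T'<T$. For large $k$ we have $T'<t_k-S_k\tau_k$. On $[-2S_0,T']$ the layers of stage $k$ then vanish, and its corrections carry the weight $W=\exp(-h_k^{-4})$. Since $\|f\|_{H^m}\le C_mr^{-m}\|f\|_r$,
\[
\|X_{k+1}-X_k\|_{W^{2,\infty}(-2S_0,T';H^m)}\le C_m\exp(2mh_k^{-3}-h_k^{-4}).
\]
This is summable for every $m$. The limit is exact on $[-2S_0,T)$. It yields a solution of \eqref{bou} with values in every $H^m$ and with $\theta$ compactly supported. Smoothness in time follows from the equations.

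At time $t_k$ the solution $X_k$ has $G_2=(2+o(1))\tau_k^{-2}$ at the label $0$. By \eqref{total}, stage $k$ changes this value by $o(\tau_k^{-2})$. Later stages change it only by their negligible errors. Hence $\|\nabla\theta(t_k)\|_{L^\infty}\ge\tau_k^{-2}\to\infty$.

It remains to prove the upper bounds. We have $E((t-t_k)/\tau_k)\lesssim E_k:=e^{-(T-t)/d_k}$, and the negligible errors are summable in the original units. So \eqref{total} and $(*)$ give
\begin{align*}
\|\omega\|_{L^\infty}&\lesssim1+\sum_kh_k^{1/3}Z_k\,d_k^{-1}E_k,&
\|\partial_1\theta\|_{L^\infty}&\lesssim1+\sum_kh_k^{1/3}Z_k^2\,d_k^{-2}E_k,\\
\|\nabla v\|_{L^\infty}&\lesssim1+\sum_kZ_k\,d_k^{-1}E_k,&
\|\nabla\theta\|_{L^\infty}&\lesssim1+\sum_kh_k^{-200}Z_k^2\,d_k^{-2}E_k .
\end{align*}
From here on constants may depend on the sequence $(h_k)$. Suppose that $f(x)$ is a negative power of $x$ times powers of $\log(3/x)$ and $\log\log(3/x)$. Since $d_{k+1}\le d_k/2$, we then have $\sum_{k\ge1}f(d_k)e^{-x/d_k}\lesssim f(x)$ for $0<x\le1$.

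For (i) take $h_k=(k+k_0)^{-6}$. For large $k$ we have $Z_k\approx\log k$ and $\ell_k:=\log(3/d_k)\approx k\log k$. Hence
\[
h_k^{1/3}Z_k^2\lesssim\ell_k^{-3/2},\qquad Z_k\lesssim\log\ell_k,\qquad h_k^{-200}Z_k^2\lesssim\ell_k^{1200}.
\]
For (ii) take $h_0=k_0^{-6}$ and $h_{k+1}=h_k^{1.01}$. Then $\log(1/d_k)\approx Z_k$ for $k\geq1$, so $h_k^{1/3}Z_k^2\lesssim d_k^{\gamma_0}$ for some $\gamma_0\in(0,1)$. In both cases the stated bounds follow once $[-2S_0,T)$ is mapped onto $[-1,0)$ by the scaling used in Step 7. Either set of bounds makes the integral in the theorem finite. \hfill$\blacksquare$

\bigskip
\noindent{\bf Proof of Theorem \ref{thm2}:}
Let $U=\|v\|_{W^{2,p_0}}$, $\Theta=\|\theta\|_{W^{2,p_0}}$ and $Y=\log(e+U+\Theta)$. Let $a=1+\|\omega\|_{\dot B^0_{\infty,\infty}}$, which lies in $L^1(-1,0)$. The usual $W^{2,p_0}$ estimates (compare \cite{CW}) and the logarithmic Sobolev inequality \cite{KOT} read
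\begin{gather*}
U'\lesssim\|\nabla v\|_{L^\infty}U+\Theta,\qquad\Theta'\lesssim\|\nabla v\|_{L^\infty}\Theta+\|\nabla\theta\|_{L^\infty}U,\\
\|\nabla v\|_{L^\infty}\lesssim a\log(e+U).
\end{gather*}
In this proof constants may depend on the solution. Suppose that $\|\nabla\theta\|_{L^\infty}\le b^2$ on $[t_1,t_2]$, with $b\ge1$ smooth and nondecreasing. Then $\Psi=e+U+\Theta/b$ satisfies $(\log\Psi)'\lesssim a\log\Psi+b$. Hence
\begin{equation}\label{Y}
Y(t_2)\lesssim Y(t_1)+\int_{t_1}^{t_2}b\,dt+\log b(t_2).
\end{equation}

We use the time variable $s=\log(1/(-t))$. Call $s$ \emph{active} if $\|\nabla\theta\|_{L^\infty}\ge e^{3s/2}$ at that time, and call an integer $i\ge1$ active if $[2^i,2^{i+1}]$ contains an active time. If only finitely many integers are active, then \eqref{cw1} holds and the theorem follows.

Otherwise let $i<i'$ be large consecutive active integers, and let $s'$ be the first active time in $[2^{i'},2^{i'+1}]$. Apply \eqref{Y} with $b=Ce^s\log(s+3)$ for $s\le2^{i+1}$, and with $b=e^{3s/4}$ for $2^{i+1}<s<s'$. This gives $Y\lesssim i2^i+2^{i'}$ for $s\le s'$.

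By hypothesis, $\log\|\nabla\theta\|_{L^\infty}\le s'+O(\log\log s')$ at time $s'/2$. So this logarithm grows by at least $s'/3$ on $[s'/2,s']$. Its derivative in $t$ is at most $\|\nabla v\|_{L^\infty}\lesssim aY$. Therefore
\[
\int_{\{s'/2\le s\le s'\}}a\,dt\gtrsim\frac{2^{i'}}{i2^i+2^{i'}}\gtrsim\min\Big\{1,\frac{i'-i}i\Big\}\ge\min\Big\{1,\log\frac{i'}i\Big\}.
\]
These intervals have bounded overlap, while the right side has infinite sum over the consecutive active pairs. This contradicts $a\in L^1$. \hfill$\blacksquare$

\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge and T. Buckmaster, {\it Blowup for the Boussinesq equations with smooth forcing}, preprint (2026).
\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, {\it Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, {\it Remarks on the breakdown of smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. {\bf 94} (1984), 61--66.
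\bibitem{BL} J. Bourgain and D. Li, {\it Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. {\bf 201} (2015), 97--157.
\bibitem{CC} D. Chae and P. Constantin, {\it Remarks on type I blow up for the 3D Euler equations and the 2D Boussinesq equations}, arXiv:2103.10672.
\bibitem{CN} D. Chae and H.-S. Nam, {\it Local existence and blow-up criterion for the Boussinesq equations}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 127} (1997), 935--946.
\bibitem{CW} D. Chae and J. Wolf, {\it On the regularity of solutions to the 2D Boussinesq equations satisfying Type I conditions}, arXiv:1709.02030.
\bibitem{CH} J. Chen and T. Y. Hou, {\it Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data}, arXiv:2210.07191.
\bibitem{CLM} D. C\'ordoba, A. La\'in-Sanclemente and L. Mart\'inez-Zoroa, {\it Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force} (2025).
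\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, {\it Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE (2025).
\bibitem{CrCr} A. D. D. Craik and W. O. Criminale, {\it Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London Ser. A {\bf 406} (1986), 13--26.
\bibitem{Dan} R. Danchin, {\it Remarks on the lifespan of the solutions to some models of incompressible fluid mechanics}, arXiv:1201.6326.
\bibitem{ES} W. E and C.-W. Shu, {\it Small-scale structures in Boussinesq convection}, Phys. Fluids {\bf 6} (1994), 49--58.
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, {\it Finite-time singularity formation for strong solutions to the Boussinesq system}, arXiv:1708.02724.
\bibitem{EP} T. M. Elgindi and F. Pasqualotto, {\it From instability to singularity formation in incompressible fluids}, preprint (2023).
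\bibitem{KOT} H. Kozono, T. Ogawa and Y. Taniuchi, {\it The critical Sobolev inequalities in Besov spaces and regularity criterion to some semi-linear evolution equations}, Math. Z. {\bf 242} (2002), 251--278.
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, {\it Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.
\bibitem{Zh} F. Zheng, {\it Finite-time blowup of the Euler equation without forcing}, arXiv:2610.02509 (an exposition of OpenAI's construction).
\end{thebibliography}
\end{document}
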